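\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dd}{\mathrm{d}}
\numberwithin{equation}{section}

\title{Isomonodromic deformations of $\lambda$-connections near singular spectral curves and the $ADE$ models}
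\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study isomonodromic deformations of meromorphic $\lambda$-connections as $\lambda\to0$,
in arbitrary rank and genus, with regular, unramified and ramified poles.
Near a compact Hitchin fiber whose spectral curve has a simple singularity away from the poles,
we construct maps from charts of the Hodge moduli space to a space of polynomial systems
which depends only on the $ADE$ type of the singularity.
They send every isomonodromic deformation to a single isomonodromy class of polynomial systems,
with an error $e^{-c/|\lambda|}$, on a time domain independent of $\lambda$.
No assumption is made on the monodromy or on $\arg\lambda$.
For a cusp, this reduces all these equations to the first Painlev\'e equation.
\end{abstract}

\section{Introduction}

\subsection{Background}

The Hodge moduli space of $\lambda$-connections degenerates the moduli space of connections
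to that of Higgs bundles.
Inaba and Komyo \cite{IK} constructed it for generic ramified irregular singularities
and proved that it is smooth and relatively symplectic.
Over $\lambda\neq0$ it carries the isomonodromy foliation \cite{JMU,Ina},
whose leaves include the solutions of the Painlev\'e, Garnier and Schlesinger equations.
They raise the problem of understanding this foliation as $\lambda\to0$.

The first approximation is well known \cite{Tks,LO,Kri}.
During a time of order $|\lambda|$ a leaf follows a Hitchin flow,
and during a time of order one its spectral curve drifts.
The description by linear motion on a slowly varying Jacobian fails
when the spectral curve becomes singular.
Such a place is a turning point of the nonlinear equation.

It has long been expected that the behavior there is universal.
Kitaev \cite{Kit} identified the first and second Painlev\'e hierarchies
as the special functions attached to the isomonodromic collision of turning points.
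Kawai and Takei \cite{KT1} transformed formal solutions of each Painlev\'e equation
into formal solutions of the first one near a simple turning point.
This formal theory was extended to several hierarchies \cite{KT2},
to formal power series solutions with larger Lax pairs \cite{Tak},
and to Stokes segments \cite{Iwa}.
For matrix models, a singularity $y^n=x^k$ is expected to produce the $(n,k)$ string equation \cite{BE,BBE}.

For actual solutions, the results known to us treat particular equations,
and usually particular monodromy data, in a window which shrinks with $\lambda$;
see \cite{FIK,KK,CK,BT,BM,Hay}.
Borel summability of the power series solutions of the six Painlev\'e equations
is known on suitable domains away from the turning points; see \cite{ALM} and its references.

In this paper, we prove universality for all simple singularities
and for all solutions near the singular fiber,
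with exponential accuracy and on a fixed domain.

\subsection{Main results}

Let $X$ be a compact Riemann surface and $D$ an effective divisor.
We consider the stable $\lambda$-connections with a parabolic frame of \cite{IK},
with fixed rank $r$, degree and weights.
At a simple pole they carry a full flag preserved by the residue.
At a pole of order $k\geq2$ with local coordinate $z$, they have in some frame the form
\begin{equation}\label{eq:pole}
 \nabla=\lambda\dd+a(z)\frac{\dd z}{z^k}+R(z)\dd z
\end{equation}
with $R$ holomorphic.
Here $a(z)$ is the direct sum of the multiplications by polynomials $a_i(w)$,
of degree at most $r_i(k-1)$,
on the $\C\{z\}$-modules $\C\{w\}$ with $w^{r_i}=z$, in the bases $1,w,\ldots,w^{r_i-1}$.
The numbers $a_i(0)$ are distinct, and $a_i'(0)\neq0$ if $r_i\geq2$.

Let $(X,D)$ and the irregular parts of the exponents depend holomorphically on a point
of a polydisc $\cT$, the space of times.
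Let $\cM$ be the relative moduli space, in which $\lambda$ and the residual exponents
vary subject to the Fuchs relation.
The construction and the smoothness proof in \cite[Section 3.1, Proposition 4.4]{IK}
apply over this base.
Thus $\cM$ is a complex manifold with local universal families.
Fix a distance on it.
An \emph{isomonodromic path} is a piecewise smooth path in a leaf of the isomonodromy foliation.
Along it $\lambda\neq0$ and the residual exponents are constant.
Its \emph{length} is the length of its projection to $\cT$.

Set $\cM_0=\{\lambda=0\}$.
A \emph{Hitchin fiber} $K\subset\cM_0$ is obtained by fixing the time, the exponents
and the characteristic polynomial of the Higgs field.
It is compact if its spectral curve is reduced and irreducible (Lemma~\ref{lem:compact}).

On a coordinate disc disjoint from $D$ we write $\nabla=\lambda\dd-A(x)\dd x$.
A holomorphic invertible matrix $G(x)$ acts by the gauge transformation
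\[
 G\cdot A:=GAG^{-1}+\lambda G'G^{-1}.
\]
The \emph{spectral sheaf} of $A$ is the sheaf $\cS(A):=\coker(y-A(x))$ on the $(x,y)$-plane.
For $\lambda=0$ it is supported on the spectral curve.

We now define the models.
For each $ADE$ type $\Gamma$, take the following polynomial $f_\Gamma$.
It has degree $n$ in $y$ and is homogeneous when $x,y$ have weights $1,\sigma$.
\[
\begin{array}{c|ccccc}
\Gamma & A_k\ (k\geq1) & D_k\ (k\geq4) & E_6 & E_7 & E_8\\ \hline
f_\Gamma & y^2-x^{k+1} & y^{k-1}-x^2y & y^3-x^4 & y^3-x^3y & y^3-x^5\\
\sigma & (k+1)/2 & 2/(k-2) & 4/3 & 3/2 & 5/3
\end{array}
\]
In every case
\begin{equation}\label{eq:simple}
 (n-2)\sigma<2 .
\end{equation}
Parametrize each branch of $f_\Gamma=0$ with $x=s^l$, and take the basis $1,s,\ldots,s^{l-1}$
of $\C[s]$ over $\C[x]$.
Let $A_\Gamma(x)$ be the direct sum of the matrices of multiplication by $y$,
and let $\Theta=\diag(\theta_1,\ldots,\theta_n)$ be the direct sum of the matrices
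$\diag(0,1/l,\ldots,(l-1)/l)$. Then
\[
 A_\Gamma(x)=x^\sigma x^{-\Theta}Jx^{\Theta},\qquad 0\leq\theta_i<1,
\]
where $J$ is constant with distinct eigenvalues.
With $e_{ij}$ the matrix units, give $x^ke_{ij}$ the \emph{weight} $k+\theta_i-\theta_j$.
So $A_\Gamma$ has weight $\sigma$.

\begin{Def}\label{def:model}
The \emph{model of type $\Gamma$} is the affine space $\cN_\Gamma$ of polynomial matrices
\[
 A=A_\Gamma+(\text{terms of weight}<\sigma).
\]
For $\lambda\neq0$, we say that $A,\tilde A\in\cN_\Gamma$ \emph{have the same Stokes data}
if $\tilde A=G\cdot A$ for an entire invertible $G$ with
$\log^+|G(x)^{\pm1}|=o(|x|^{\sigma+1})$.
\end{Def}

This is the usual notion.
Indeed, since $J$ has distinct eigenvalues, the Stokes filtrations of $\lambda\psi'=A\psi$
are the filtrations by exponential type with respect to $|x|^{\sigma+1}$.
The systems with given Stokes data represent one solution of the isomonodromy equations on $\cN_\Gamma$,
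together with its Schlesinger transforms when $f_\Gamma$ is reducible.
The types $A_2$, $A_3$ and $D_4$ give Painlev\'e I, II and IV.
The types $A_k$ give the first and second Painlev\'e hierarchies,
and $E_6$, $E_8$ give the $(3,4)$ and $(3,5)$ string equations.
We use these identifications only for $A_2$.

Call a map from an open subset of $\cM$ to a Banach space \emph{regular}
if it is holomorphic on each fiber of $\lambda$
and differs by $O(\lambda)$ from a bounded holomorphic map.

\begin{Thm}\label{thm:main}
Let $K\subset\cM_0$ be a compact Hitchin fiber.
Let $o$ be a simple singularity of type $\Gamma$ of its spectral curve, not lying over $D$.
Then there are finitely many open sets $U_a\subset\cM$ covering $K$,
regular maps $\Psi_a\colon U_a\to\cN_\Gamma$, and constants $c,\delta>0$
with the following properties.
\begin{enumerate}
\item[\textup{(1)}]
For $m\in U_a\cap\cM_0$, the spectral sheaf of $m$ on a fixed neighborhood of $o$
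is isomorphic to the pullback of $\cS(\Psi_a(m))$ by an open embedding preserving $\dd x\wedge\dd y$.
The embedding and the isomorphism depend holomorphically on $m$.
\item[\textup{(2)}]
Let $\dist(m,K)<\delta$ and $\lambda=\lambda(m)\neq0$.
Every path in $\cT$ of length less than $\delta$ starting at the time of $m$
lifts to an isomonodromic path in $\bigcup U_a$ starting at $m$.
\item[\textup{(3)}]
If such a path joins $m\in U_a$ to $\tilde m\in U_b$,
there is $A^\sharp\in\cN_\Gamma$ with the same Stokes data as $\Psi_a(m)$ such that
\[
 |\Psi_b(\tilde m)-A^\sharp|\leq e^{-c/|\lambda|}.
\]
\end{enumerate}
\end{Thm}

Statement (1) says that $\Psi_a$ retains all the local spectral data at $o$,
and (3) says that these data evolve by the model equation.
The spectral curve may have any genus and further singularities,
and $o$ may be in any position relative to the projection to $X$.
A path as in (2) can pass through about $\delta/|\lambda|$ charts.
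Since the charts cover the whole fiber,
the theorem holds also at the movable poles of the solution.

For a cusp, the theorem takes the following form.

\begin{Cor}\label{cor:PI}
Let $o$ be an ordinary cusp.
Then there are regular functions $q_a,p_a,t_a$ on $U_a$ with the following properties.
\begin{enumerate}
\item[\textup{(1)}]
For $m,\tilde m$ as in Theorem~\textup{\ref{thm:main}~(3)}, let $q(t)$ be the solution of
\begin{equation}\label{eq:PI}
 \lambda^2\ddot q=6q^2+2t
\end{equation}
with $q=q_a(m)$ and $\lambda\dot q=2p_a(m)$ at $t=t_a(m)$. Then
\[
 \big|q_b(\tilde m)-q(t_b(\tilde m))\big|+\big|2p_b(\tilde m)-\lambda\dot q(t_b(\tilde m))\big|
 \leq e^{-c/|\lambda|}.
\]
\item[\textup{(2)}]
Let $m_0\in K\cap U_a$ be a point whose spectral sheaf is not invertible on the spectral curve at $o$.
If some tangent vector to $\cM_0$ at $m_0$ deforms the cusp nontrivially,
then $\dd q_a,\dd p_a,\dd t_a$ are linearly independent on $T_{m_0}\cM_0$.
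\end{enumerate}
\end{Cor}

Writing $q(t)=\lambda^{2/5}u(\lambda^{-4/5}t)$ removes $\lambda$ from \eqref{eq:PI}.
So the usual double scaling window is the part $t_a=O(|\lambda|^{4/5})$ of our domain.
Corollary~\ref{cor:PI} is a counterpart, for actual solutions and in any rank and genus,
of the formal reductions in \cite{KT1,KT2,Tak}.
We do not claim an exact conjugacy or Borel summability,
and we do not compute the Stokes data of $\Psi_a(m)$ from the global monodromy of $m$.

The proof measures the distance between two systems on a disc
by the least size of a gauge transformation between them.
An isomonodromic path of small length gives a transformation of size $e^{\varepsilon/|\lambda|}$
with $\varepsilon$ small.
We show that this weak relation survives the reduction to $\cN_\Gamma$.
We then show that on $\cN_\Gamma$ it forces the Stokes data to agree
after an exponentially small perturbation (Proposition~\ref{prop:rigid}).
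No global Stokes graph is needed.

Several tools are borrowed.
The truncated derivative in Section~\ref{sec:local} is a form of optimal truncation (cf.\ \cite{Nei}),
and Lemma~\ref{lem:gronwall} is a standard device of Gevrey asymptotics (cf.\ \cite{CRSS}).
Proposition~\ref{prop:versal} uses Moser's path method.
Its closest predecessors are Sibuya's uniform simplification \cite{Sib}
and Colin de Verdi\`ere's semiclassical versal deformations \cite{CdV}.
The gluing in Proposition~\ref{prop:rigid} is a $\bar\partial$-version of the small norm argument of \cite{DZ}.

\subsection{The organization of this paper}

Section~\ref{sec:global} contains the only global step,
a bound for isomonodromic transport near $K$.
In Section~\ref{sec:local}, we isolate the point $o$ and bring the local systems close to $A_\Gamma$.
Section~\ref{sec:model} proves the versality of $\cN_\Gamma$ and the rigidity of its Stokes data.
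Theorem~\ref{thm:main} and Corollary~\ref{cor:PI} are deduced in Section~\ref{sec:proof}.

Throughout, $C$ and $c$ denote positive constants independent of $\lambda$,
which may change from line to line.

\section{Isomonodromic deformation near a Hitchin fiber}\label{sec:global}

In this section, we estimate how the restriction of a connection to a disc
changes along an isomonodromic path.
Fix a small coordinate disc $\Delta\subset X\setminus D$, with $o$ lying over its center $x=0$.

\subsection{The isomonodromy vector fields}

The complement of a closed disc in $X$ is Stein.
So, after shrinking $\cT$, the family of curves is obtained
by varying the gluing map of one disc $\Delta_*$ disjoint from $D$ and $\Delta$.
The poles and the relevant jets of their coordinates can be kept fixed.

\begin{Lem}\label{lem:lax}
Let $\tau$ be a constant vector field on $\cT$.
Near each point of $K$, the product of $\lambda$ and the isomonodromic lift of $\tau$
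extends to a holomorphic vector field $V_\tau$.
If $\lambda\dd-A\,\dd x$ is the restriction to $\Delta$ of a local universal family, then
\begin{equation}\label{eq:lax}
 V_\tau A=\lambda B_\tau'+[B_\tau,A]
\end{equation}
for a holomorphic matrix $B_\tau(x;m)$.
\end{Lem}

\begin{proof}
We construct a deformation over $\C[s]/(s^2)$ in which the time moves by $s\lambda\tau$.
Keep the connection unchanged outside $\Delta_*$ and small discs around the irregular poles.
The gluing map of $\Delta_*$ changes by $s\lambda v$ for a vector field $v$ on an annulus.
Lift this change to the bundle by $1+s\nabla_v$.
The lift preserves $\nabla$ and is holomorphic at $\lambda=0$.

At an irregular pole use the frame \eqref{eq:pole}, and put $\nu=a\,\dd z/z^k$.
Let $\varphi$ be the direct sum of the multiplications by the primitives,
without constant term, of $\partial_\tau a_i(w)\,\dd z/z^k$.
With $\Theta_z=\bigoplus_i\diag(j/r_i)_{0\leq j<r_i}$, we have the matrix identity
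\[
 \dd\varphi=\partial_\tau\nu-[\Theta_z,\varphi]\frac{\dd z}{z}.
\]
By Nakayama's lemma, $a$ generates the $\C\{z\}$-algebra $\prod_i\C\{w\}$.
Hence $z^{k-1}\varphi=\sum_{l<r}b_l(z)a^l$ with $b_l$ holomorphic in $z$ and in the parameters. Set
\[
 u=\varphi+u_1,\qquad
 u_1=\sum_l b_l\sum_{i+j=l-1}a^i(zR-\lambda\Theta_z)a^j .
\]
Then $u_1$ is holomorphic and $[u_1,a]=[zR-\lambda\Theta_z,z^{k-1}\varphi]$. Therefore
\[
 \lambda\,\dd u+[\nu+R\,\dd z,u]\equiv\lambda\,\partial_\tau\nu
\]
modulo holomorphic forms.
So regluing the bundle by $1+su$ changes the exponents by $s\lambda\partial_\tau\nu$.

This deformation is holomorphic in all the data and defines $V_\tau$.
For $\lambda\neq0$, the connection extends in the direction $s$ to a flat meromorphic connection,
so the deformation is the isomonodromic one \cite{JMU,Ina}.
It is trivial over $\Delta$.
Comparing it with the pullback of the universal family gives \eqref{eq:lax}.
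\end{proof}

\begin{Lem}\label{lem:compact}
A Hitchin fiber with reduced and irreducible spectral curve is compact.
\end{Lem}

\begin{proof}
The Higgs bundles of given degree with this spectral curve
are parametrized by a compactified Jacobian \cite{BNR}, which is projective \cite{AK}.
They have no nontrivial invariant subbundles, so stability is automatic.
Over an irregular pole the spectral curve is smooth, by Eisenstein's criterion.
Hence the Higgs field is cyclic there,
and its characteristic polynomial determines its conjugacy class modulo $z^k$.
So the frame exists, and it is unique because the centralizer of $a$ is the algebra generated by $a$.
At a simple pole the admissible flags form a closed subset of a flag variety.
Thus the fiber is a continuous image of a compact space.
\end{proof}

\subsection{Atlases of local systems}

Fix a compact Hitchin fiber $K$.
A \emph{$\delta$-pair} $(m,\tilde m)$ consists of the endpoints of an isomonodromic path
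of length less than $\delta$ with $\dist(m,K)<\delta$.
Note that $\lambda\to0$ as $\delta\to0$.

\begin{Def}\label{def:atlas}
An \emph{atlas} consists of a disc $\Delta$ centered at $0$,
finitely many open sets $U_a\subset\cM$ covering $K$,
and regular maps $A_a$ from $U_a$ to the bounded holomorphic square matrices of a fixed size on $\Delta$,
such that:
\begin{enumerate}
\item[(i)] for $m\in K\cap U_a$, the polynomial $f(x,y)=\det(y-A_a(x;m))$ is independent of $a$ and $m$;
\item[(ii)] for every $\varepsilon>0$ there is $\delta>0$ such that,
for every $\delta$-pair $(m,\tilde m)\in U_a\times U_b$,
we have $A_b(\tilde m)=G\cdot A_a(m)$ with $|G^{\pm1}|\leq e^{\varepsilon/|\lambda|}$ on $\Delta$.
\end{enumerate}
\end{Def}

We may shrink $\Delta$, refine the cover,
and apply to each $A_a$ a fixed gauge transformation which is bounded together with its inverse.
So to construct a new atlas from a given one,
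it suffices to work near each point $m_0\in K$,
choose a finite subcover, and check (ii).

\begin{Prop}\label{prop:global}
Every neighborhood of $K$ contains the isomonodromic lifts of all sufficiently short paths
starting sufficiently near $K$, and these lifts exist.
The restrictions to $\Delta$ of local universal families form an atlas.
\end{Prop}

\begin{proof}
Cover a compact neighborhood $K'$ of $K$ by finitely many open sets $U_a$,
each relatively compact in a chart where Lemma~\ref{lem:lax} holds on a slightly larger disc.
On overlaps, $A_a$ and $A_b$ are related by gauge transformations
which are uniformly bounded together with their inverses.

Let $h_a(m)$ consist of the time, the residual exponents,
and a jet at $x=0$ of $\det(y-A_a(x;m))$.
Take the jet long enough to determine the global characteristic polynomial when $\lambda=0$.
Then $h_a-h_b=O(\lambda)$, and $V_\tau h_a=O(\lambda)$ by \eqref{eq:lax}.
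Patch the $h_a$ to a smooth map $h$ by a partition of unity.
Its derivatives along the real and imaginary parts of $V_\tau$ are $O(\lambda)$.

Parametrize an isomonodromic path of length $\ell$ by $s\in[0,\ell/|\lambda|]$,
so that its velocity is $V_\tau$ with $|\tau|=1$.
While it stays in $K'$, the function $|h-h(K)|+|\lambda|$ changes by at most $C\ell$.
This function vanishes exactly on $K$, and the first assertion follows by compactness.

The velocity is bounded.
So we can cut the path into at most $1+C\ell/|\lambda|$ pieces,
each of duration at most one and contained in one chart.
On each piece, the solution of $\partial_sG=B_\tau G$ starting at the identity
is a gauge transformation between the endpoints, by \eqref{eq:lax}.
It is bounded together with its inverse.
The product of these and of the changes of chart satisfies
$|G^{\pm1}|\leq C^{1+C\ell/|\lambda|}$, which gives (ii).
\end{proof}

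\section{Reduction of the local systems}\label{sec:local}

In this section, we replace the atlas of Proposition~\ref{prop:global}
by one whose matrices are close to $A_\Gamma$.

\subsection{The truncated derivative}

Let $\cO_\rho$ be the Banach algebra of series $g=\sum g_jx^j$ with
$\|g\|_\rho=\sum|g_j|\rho^j<\infty$.
We use the same notation for vectors and matrices.
Given $b>0$, define
\[
 \cD_\lambda x^j=
 \begin{cases}\lambda jx^{j-1}&(j|\lambda|\leq b),\\ 0&(j|\lambda|>b).\end{cases}
\]
Checking on monomials gives
\begin{equation}\label{eq:trunc}
 \|\cD_\lambda g\|_\rho\leq\frac b\rho\|g\|_\rho,\quad
 \|\cD_\lambda g\|_{\rho/2}\leq C|\lambda|\|g\|_\rho,\quad
 \|\lambda g'-\cD_\lambda g\|_{\rho/2}\leq Ce^{-c/|\lambda|}\|g\|_\rho .
\end{equation}
In each application $b$ is chosen small and then fixed.
Thus $\cD_\lambda$ is a small bounded operator on both $\cO_\rho$ and $\cO_{\rho/2}$,
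uniformly in $\lambda$.
The next lemma removes the resulting error.

\begin{Lem}\label{lem:gronwall}
Given $C_1,c_1>0$, there is $\rho_1>0$ such that the following holds for small $\lambda\neq0$.
Let $A,\tilde A,G$ be holomorphic on $|x|<\rho$, where $\rho\leq\rho_1$, and assume
\[
 |\tilde A|\leq C_1,\qquad |G^{-1}|\leq e^{c_1/(4|\lambda|)},\qquad
 |\lambda G'-\tilde AG+GA|\leq e^{-c_1/|\lambda|}.
\]
Then $\tilde A=(gG)\cdot A$ for some $g$ with $|g^{\pm1}|\leq2$.
\end{Lem}

\begin{proof}
The matrix $E=G\cdot A-\tilde A$ is bounded by $e^{-3c_1/(4|\lambda|)}$.
Solve $\lambda g'=\tilde Ag-g(\tilde A+E)$ with $g(0)=I$.
Gronwall's inequality along rays gives
$|g-I|\leq e^{(2C_1+1)\rho/|\lambda|}\sup|E|$.
So $\rho_1=c_1/(8C_1+4)$ works.
\end{proof}

\subsection{Splitting off the singular point}

After adding a constant scalar to all $A_a$, we may assume $o=(0,0)$.
Call an atlas \emph{centered} if $f(0,y)$ is a power of $y$
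and, for $m\in U_a\cap\cM_0$, the sheaf $\cS(A_a(m))$ near the origin
is identified with the spectral sheaf of $m$ near $o$.
The identification is required to be holomorphic in $m$
and to cover a fixed change of coordinates preserving $\dd x\wedge\dd y$.

\begin{Prop}\label{prop:split}
There exists a centered atlas.
\end{Prop}

\begin{proof}
Write $f=f_1f_2$ with $f_1,f_2$ monic in $y$,
where $f_1(0,y)$ is a power of $y$ and $f_2(0,0)\neq0$.
Shrink $\Delta$ so that the roots of $f_1$ and those of $f_2$ lie in disjoint compact sets.
Given $m_0\in K\cap U_a$, a fixed gauge transformation makes $A_a(m_0)$ block diagonal,
with characteristic polynomials $f_1$ and $f_2$.
Let $\rho$ be less than the radius of $\Delta$.

For $A$ near $A_a(m_0)$, consider the equation
\[
 \cD_\lambda Z=(A(I+Z))^{\rm off}-Z\,(A(I+Z))^{\rm diag}
\]
for a block off-diagonal $Z$ over $\cO_\rho$.
The linearization of the right side at $(A_a(m_0),0)$ is $Z\mapsto[A_a(m_0),Z]$,
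which is invertible over $\cO_\rho$ and over $\cO_{\rho/2}$.
By the implicit function theorem there is a small solution $Z_\lambda(A)$, holomorphic in $A$.
By \eqref{eq:trunc}, it solves the equation for $\lambda=0$ up to $O(\lambda)$ in $\cO_{\rho/2}$.
Hence $\|Z_\lambda-Z_0\|_{\rho/2}=O(\lambda)$.

Write $(A(I+Z_\lambda))^{\rm diag}=A_1\oplus A_2$.
For $A=A_a(m)$, the blocks are regular maps.
By \eqref{eq:trunc} and Lemma~\ref{lem:gronwall}, on a smaller disc,
$A_1\oplus A_2$ is related to $A$ by a gauge transformation bounded together with its inverse.
So the matrices $A_1\oplus A_2$ form an atlas.
We claim that the first blocks also form one. It is then centered.

Let $\tilde A_1\oplus\tilde A_2=G\cdot(A_1\oplus A_2)$ with $|G^{\pm1}|\leq e^{\varepsilon/|\lambda|}$.
The block $G_{12}$ satisfies $\lambda G_{12}'=\tilde A_1G_{12}-G_{12}A_2$.
Since the spectra are separated, $|G_{12}|\leq C|\lambda||G_{12}'|$.
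By Cauchy's estimate, decreasing the radius by $2C|\lambda|$ at least halves $\sup|G_{12}|$.
On the disc of half the radius we get $|G_{12}|\leq Ce^{(\varepsilon-c)/|\lambda|}$,
with $c$ independent of $\varepsilon$.
Now $G_{11}(G^{-1})_{11}=I-G_{12}(G^{-1})_{21}$.
So for $2\varepsilon<c$ and small $\lambda$, the block $G_{11}$ is invertible and
$|G_{11}^{\pm1}|\leq2e^{\varepsilon/|\lambda|}$.
Since $\tilde A_1=G_{11}\cdot A_1$, the claim follows.
\end{proof}

\subsection{The local Fourier transform}

The following transformation may change the size of the matrices.
It is the reason why the model depends only on $\Gamma$.

\begin{Prop}\label{prop:fourier}
Given a centered atlas with $k:=\ord_xf(x,0)<\infty$,
there is a centered atlas of $k\times k$ matrices
whose spectral sheaves are obtained by the change of coordinates $(x,y)\mapsto(y,-x)$.
\end{Prop}

\begin{proof}
Choose $\rho$ such that $\Delta$ contains $|x|\leq2\rho$ and $f(x,0)$ has no zero there other than $0$.
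Let $m_0\in K\cap U_a$.
The cokernel of multiplication by $A_a(m_0)$ on vectors over $\cO_\rho$, or over $\cO_{\rho/2}$,
has dimension $k$.
Choose a map $\iota$ from $\C^k$ to polynomial vectors which splits both cokernels.
For $A$ near $A_a(m_0)$ and small $\eta\in\C$, every vector $g$ has a unique decomposition
\begin{equation}\label{eq:division}
 g=(A-\cD_\lambda-\eta)Qg+\iota Rg .
\end{equation}
The operators $Q,R$ are uniformly bounded for both radii, compatible with restriction,
and holomorphic in $(A,\eta)$. Also $R\iota=I$. Define
\[
 \hat A(\eta):=-R\,x\,\iota .
\]
Applying the operator $R_0$ for $\lambda=0$ to \eqref{eq:division} gives $R-R_0=R_0\cD_\lambda Q$.
This is $O(\lambda)$ on $\cO_\rho$, so $\hat A$ is regular in $m$.
For $\lambda=0$, the matrix $\hat A(\eta)$ is the action of $-x$ on $\coker(A-\eta)$.
These cokernels form the direct image of $\cS(A)|_{|x|<\rho}$ under the projection $y$.
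This proves the assertion on spectral sheaves.
Condition (i) of Definition~\ref{def:atlas} follows,
because the characteristic polynomial is the Weierstrass generator of the Fitting ideal.

It remains to prove (ii).
Let $\tilde A=G\cdot A$ with $|G^{\pm1}|\leq e^{\varepsilon/|\lambda|}$,
and mark the operators attached to $\tilde A$ by a tilde.
Put $Y=A-\lambda\partial_x$, so that $[x,Y]=\lambda$ and $\tilde YG=GY$.
Write $\equiv$ for equality of operators on $\cO_\rho$ up to $O(e^{-c/|\lambda|})$,
uniformly for small $\eta$, with $c$ independent of sufficiently small $\varepsilon$.
From \eqref{eq:trunc} and \eqref{eq:division} we obtain:
\begin{itemize}
\item[(a)] $R(Y-\eta)\equiv0$;
\item[(b)] if a $\C^k$-valued operator $\ell$ has norm $O(e^{\varepsilon/|\lambda|})$ on $\cO_{\rho/2}$
and $\ell(Y-\eta)\equiv0$, then $\ell\equiv\ell\iota R$.
\end{itemize}
Differentiating (a) in $\eta$ gives $(\partial_\eta R)(Y-\eta)\equiv R$,
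while $Rx(Y-\eta)\equiv\lambda R$.
So (b) applies to $\ell=\lambda\partial_\eta R-Rx$.
It applies also to $\ell=\tilde RG$.
With $\hat G:=\tilde RG\iota$, we get
\[
 \lambda\partial_\eta R\equiv Rx+\hat AR,\qquad \tilde RG\equiv\hat GR .
\]
Since $G$ commutes with $x$, it follows that
\[
 \lambda\partial_\eta\hat G\equiv\tilde RGx\iota+\hat{\tilde A}\hat G
 \equiv\hat{\tilde A}\hat G-\hat G\hat A .
\]
Moreover $\hat G\,(RG^{-1}\tilde\iota)\equiv\tilde R\tilde\iota=I$.
Hence $|\hat G^{\pm1}|\leq Ce^{\varepsilon/|\lambda|}$.
Lemma~\ref{lem:gronwall} corrects $\hat G$ to a gauge transformation
on a disc independent of $\varepsilon$.
\end{proof}

\subsection{Normal position}

\begin{Prop}\label{prop:position}
There is a centered atlas with $f=f_\Gamma+(\text{terms of weight}>n\sigma)$.
\end{Prop}

\begin{proof}
Besides the Fourier transform, two operations preserve centered atlases.
One is the twist $A\mapsto A+\phi(x)I$ with $\phi(0)=0$,
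and the other is the scaling $A(x)\mapsto\alpha A(\alpha x)$.
A linear twist followed by the Fourier transform makes vertical
any given nonvertical line which is not tangent to the curve.
Do this for one such line.
Then $\deg_yf$ is the multiplicity of the singularity.

For $A_k$, a twist removing the trace gives $f=y^2-u(x)x^{k+1}$ with $u(0)\neq0$.
For $E_6,E_7,E_8$ it gives $f=y^3+u(x)y+v(x)$,
where $(\ord u,\ord v)$ is $(\geq3,4)$, $(3,\geq5)$, $(\geq4,5)$, respectively.

For $D_4$, choose the line to be the harmonic conjugate of one tangent with respect to the other two.
There are three such lines, so one of them is not vertical.
After the transform and the removal of the trace, the tangents have slopes $0,\pm\kappa$.

For $D_k$ with $k\geq5$, the curve is the union of a smooth branch
and a singularity $A_{k-3}$ with a different tangent. After a twist,
\[
 f=(y-\kappa x+O(x^2))\,(y^2-u(x)x^{k-2}),\qquad \kappa\,u(0)\neq0 .
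\]
Apply the Fourier transform once more.
For the weights $1$ and $2/(k-2)<1$ of the new coordinates,
the lowest part of the equation is a multiple of $y(x^2-u(0)(-y)^{k-2})$.

In every case the lowest part of $f$ is now $f_\Gamma$,
up to the value of its second coefficient, which is nonzero.
A scaling makes this coefficient $-1$.
\end{proof}

For $\mu>0$, the \emph{dilation}
\begin{equation}\label{eq:dilation}
 A(x)\mapsto\mu^{-\sigma}\mu^{\Theta}A(\mu x)\mu^{-\Theta},\qquad
 \lambda\mapsto\mu^{-\sigma-1}\lambda
\end{equation}
is compatible with gauge transformations.
It fixes $A_\Gamma$, preserves $\cN_\Gamma$ and equality of Stokes data,
and sends an atlas to an atlas for the rescaled parameter.

\begin{Prop}\label{prop:close}
Let $\varepsilon_1>0$.
After a dilation, a refinement and fixed gauge transformations,
the atlas of Proposition~\ref{prop:position} is defined on $|x|<3$
and satisfies $\|A_a(m)-A_\Gamma\|_2<\varepsilon_1$ for all $m\in U_a$.
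\end{Prop}

\begin{proof}
The polynomial $f_\Gamma(1,y)$ has simple roots.
So the branches of $f=0$ correspond to those of $f_\Gamma=0$,
with the same ramification $x=s^l$, and $y$ differs by terms of weight greater than $\sigma$.
Let $A_*$ be the matrix of $y$ on the normalization, in the bases $1,\ldots,s^{l-1}$.
After a dilation with small $\mu$, the atlas is defined on $|x|<4$,
the discriminant of $f$ vanishes there only at $0$,
and $\|A_*-A_\Gamma\|_2<\varepsilon_1/3$.
Let $A=A_a(m_0)$ with $m_0\in K$.
It suffices to show that $A$ is conjugate on $|x|\leq3$ to matrices arbitrarily close to $A_*$.

The pullback of $\cS(A)$ to the normalization, modulo torsion, is a trivial line bundle.
Hence $A=g^{-1}A_*g$ with $g$ holomorphic, and invertible for $x\neq0$.
Identify $\C\{x\}^n$ with $\tilde\cO=\prod\C\{s\}$ and put $L=g\tilde\cO$.
This is a $y$-stable lattice, and it contains $x^N\tilde\cO$ for some $N$.
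The connected commutative group $(\tilde\cO/x^N)^\times$ acts on the Grassmannian of $\tilde\cO/x^N$.
By Borel's fixed point theorem, the closure of the orbit of $L$ contains a fixed point.
A fixed point is an ideal, so it equals $h\tilde\cO$, where $h$ is a power of $s$ on each branch.
Thus there are exponentials of polynomials $u_j$
such that the $y$-stable lattices $L_j=h^{-1}u_jL$ converge to $\tilde\cO$
in the Grassmannian of $x^{-N}\tilde\cO/x^N\tilde\cO$.

Choose Laurent polynomial matrices $g_j\to I$, of bounded degree, with columns in $L_j$.
Since $L_j$ and $\tilde\cO$ have the same dimension modulo $x^N\tilde\cO$,
we have $\ord_0\det g_j\geq0$, with equality only if the columns are a basis.
For large $j$, the winding number of $\det g_j$ on $|x|=3$ is zero.
So the columns are a basis of $L_j$, and $g_j$ is invertible on $0<|x|\leq3$.
Therefore $g_j^{-1}h^{-1}u_jg$ is holomorphic and invertible on $|x|\leq3$.
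It conjugates $A$ to $g_j^{-1}A_*g_j$.
These matrices converge to $A_*$ on $|x|=3$, hence on the disc.
\end{proof}

\section{The polynomial models}\label{sec:model}

This section concerns only the space $\cN_\Gamma$.

\subsection{Versality}

\begin{Prop}\label{prop:versal}
There are $C_0,\rho_0>0$ and, for small $\lambda$,
holomorphic maps $\Phi_\lambda$ to $\cN_\Gamma$
from a fixed ball around $A_\Gamma$ for the norm $\|\cdot\|_2$,
with the following properties.
\begin{enumerate}
\item[\textup{(1)}] $|\Phi_\lambda(A)-A_\Gamma|\leq C_0\|A-A_\Gamma\|_2$, and $\Phi_\lambda=\Phi_0+O(\lambda)$.
\item[\textup{(2)}] For $\lambda\neq0$, we have $\Phi_\lambda(A)=G\cdot A$ on $|x|<\rho_0$, where
\[
 |G^{\pm1}|\leq2\exp(C_0\|A-A_\Gamma\|_2/|\lambda|).
\]
\item[\textup{(3)}] On a fixed neighborhood of the origin,
$\cS(A)$ is the pullback of $\cS(\Phi_0(A))$ by an open embedding preserving $\dd x\wedge\dd y$,
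holomorphically in $A$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $u$ be a matrix over $\cO_\rho$, let $H=\sum_{j<n}H_j(x)y^j$ with $H_j,H_j'\in\cO_\rho$,
and let $\xi$ be a polynomial matrix with terms of weight less than $\sigma$. Set
\[
 L_{A,\lambda}(u,H,\xi):=\xi-\cD_\lambda u-[u,A]-\partial_x\big(H(x,A(x))\big).
\]

\noindent\textbf{Claim.}
The operator $L_{A_\Gamma,0}$ has a right inverse $S$ which is bounded for $\rho=1$ and $\rho=1/2$.

\noindent\emph{Proof of Claim.}
It is enough to treat each monomial $R=x^ke_{ij}$, with uniform bounds.
Let $\omega$ be its weight. If $\omega<\sigma$, take $\xi=R$.
Assume $\omega\geq\sigma$.
For $x\neq0$, the space of matrices is the direct sum
of the centralizer of $A_\Gamma(x)$ and the image of $\operatorname{ad}A_\Gamma(x)$.
Let $R_1$ be the component of $R$ in the centralizer, and put $h=xR_1/(\omega+1)$.
Then
\[
 h=\sum_{j<n}H_j(x)A_\Gamma^j,
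\]
where $H_j$ is single valued on $\C^*$ and homogeneous of degree $\omega+1-j\sigma$.
By \eqref{eq:simple}, this degree is at least $1-(n-2)\sigma>-1$.
So $H_j$ is a monomial with nonnegative exponent, or zero.
Its coefficient is $O(1/(\omega+1))$.

Homogeneity gives $h'=R_1-[\Theta,h]/x$.
The commutator $[\Theta,h]$ is orthogonal to the centralizer for the trace form.
Hence $R-h'=[u,A_\Gamma]$ for a unique $u$ in the image of $\operatorname{ad}A_\Gamma$.
This $u$ is single valued of weight $\omega-\sigma\geq0$.
It is a polynomial because $|\theta_i-\theta_j|<1$.
Its coefficients are bounded, and the degrees of $u$ and $H_j$ differ from $k$ by a bounded amount.
Take $SR=(-u,-H,0)$.
\hfill$\square$

For small $b$ and $\|A-A_\Gamma\|_2$, the operator $L_{A,\lambda}S$ is close to the identity for both radii.
So $S_{A,\lambda}=S(L_{A,\lambda}S)^{-1}$ is a bounded right inverse, holomorphic in $A$.
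By \eqref{eq:trunc}, $S_{A,\lambda}-S_{A,0}$ is $O(\lambda)$ as an operator from radius $1$ to radius $1/2$.

For $0\leq s\leq1$ put
\[
 A_s=A_\Gamma+(1-s)(A-A_\Gamma)+N_s,\qquad
 (u_s,H_s,\xi_s)=S_{A_s,\lambda}(A-A_\Gamma),
\]
where $N_s$ solves the finite-dimensional equation $\partial_sN_s=\xi_s$, $N_0=0$.
The triple is $O(\|A-A_\Gamma\|_2)$, so the solution exists up to $s=1$.
Define $\Phi_\lambda(A)=A_1$. Then (1) holds, and
\begin{equation}\label{eq:path}
 \partial_sA_s=\cD_\lambda u_s+[u_s,A_s]+\partial_x\big(H_s(x,A_s)\big).
\end{equation}

For $\lambda\neq0$, put $B_s=u_s+\lambda^{-1}H_s(x,A_s)$.
Since $H_s(x,A_s)$ commutes with $A_s$, equation \eqref{eq:path} reads
\[
 \partial_sA_s=\lambda B_s'+[B_s,A_s]+E_s,\qquad \|E_s\|_{1/2}\leq Ce^{-c/|\lambda|}.
\]
Solve $\partial_sG_s=B_sG_s$ with $G_0=I$.
Then $|G_s^{\pm1}|\leq\exp(C\|A-A_\Gamma\|_2/|\lambda|)$.
The defect $W_s=\lambda G_s'-A_sG_s+G_sA$ satisfies
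$\partial_sW_s=B_sW_s-E_sG_s$ and $W_0=0$.
If the ball is small enough, $W_1$ is $O(e^{-c/(2|\lambda|)})$ on $|x|\leq1/2$.
Now Lemma~\ref{lem:gronwall} gives (2).

For $\lambda=0$, put $P=y-A_s(x)$ and omit the index $s$.
Write $H(x,y)-H(x,A)=FP=PF$, where $F$ is a polynomial in $y$ and $A$ with coefficients holomorphic in $x$.
Differentiating this identity in $x$ and in $y$, and using \eqref{eq:path}, we find
\[
 (\partial_s+H_x\partial_y-H_y\partial_x)P=(u+F_x)P+P(F_yA'-u).
\]
So along the Hamiltonian flow of $H$,
the matrix $P$ is multiplied on both sides by invertible matrices.
As $H$ is small, the flow exists up to $s=1$ on a fixed neighborhood of the origin.
This proves (3).
\end{proof}

\subsection{Rigidity of the Stokes data}

\begin{Prop}\label{prop:rigid}
For every $\rho>0$ there are $\varepsilon,c>0$ with the following property.
Let $A,\tilde A\in\cN_\Gamma$ lie within $\varepsilon$ of $A_\Gamma$, and let $0<|\lambda|\leq\varepsilon$.
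Assume that $\tilde A=G\cdot A$ with $|G^{\pm1}|\leq e^{\varepsilon/|\lambda|}$ on $|x|<\rho$.
Then there is $A^\sharp\in\cN_\Gamma$ with the same Stokes data as $A$ such that
$|\tilde A-A^\sharp|\leq e^{-c/|\lambda|}$.
\end{Prop}

\begin{proof}
Put $w=|x|^{\sigma+1}$.
After a fixed dilation, which multiplies $\varepsilon$ by a constant,
we may assume that the bound for $G$ holds on $w\leq8$.
The constants below do not depend on $\varepsilon$ once it is small.
Call a function \emph{negligible} if it is $O(e^{-c(1+w)/|\lambda|})$.
This property is stable under multiplication by $e^{C\varepsilon(1+w)/|\lambda|}$ and by powers of $1+|x|$.
We will extend $G$ to the whole plane with negligible jumps, and then remove the jumps.

\medskip\noindent
\emph{Step 1: diagonalization on sectors.}
Let $d$ be a common denominator of $\sigma$ and the $\theta_i$. We have
\[
 x^{\Theta}(A+\lambda\Theta/x)x^{-\Theta}=x^\sigma(J+J_1(x)),
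\]
where $J_1$ is a polynomial in $x^{-1/d}$ without constant term and with coefficients $O(\varepsilon)$.
Let $\Sigma$ be the part of the curve $f_\Gamma=0$ over $|x|>1$.
It is a union of punctured discs.
The eigenvalues of $A+\lambda\Theta/x$ define a holomorphic function
$\eta=y+O(\varepsilon|x|^{\sigma-1/d})$ on $\Sigma$.
On the branch $x=s^l$, the vector $(s^{-j})_{0\leq j<l}$ in the corresponding block
is an eigenvector of $A_\Gamma$, and its product with $x^\Theta$ is locally constant.
Its spectral projection is an eigenvector of $A+\lambda\Theta/x$, single valued on $\Sigma$.
Let $T$ be the matrix with these columns, indexed by the sheets of $\Sigma$.
We regard functions on $\Sigma$ as diagonal matrices.
Then $(x^\Theta T)^{\pm1}$ is bounded, and
\[
 T^{-1}\cdot A=\eta+\lambda W,\qquad
 W=-(x^\Theta T)^{-1}(x^\Theta T)'=O(\varepsilon|x|^{-1-1/d}).
\]

Choose finitely many directions $\phi_j$ $(j\geq1)$ with consecutive gaps less than $\pi/(4(\sigma+1))$.
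Use the coordinate $\zeta_j=(xe^{-\sqrt{-1}\phi_j})^{\sigma+1}$ on the sector around $\phi_j$,
and let $\Pi_j$ be the half-plane $\re\zeta_j>1$.
For two different sheets $i,l$, the function $(y_i-y_l)\,\dd x/\dd\zeta_j$ is a nonzero constant.
We choose $\phi_j$ so that none of these constants lies in $\lambda\mathbb{R}$.
By compactness of the circle, finitely many choices serve all values of $\arg\lambda$, with uniform bounds.

Let $S_{il}$ be a primitive of $(\eta_i-\eta_l)\dd x$ on $\Pi_j$.
For $i\neq l$, the real part of $S_{il}/\lambda$ is strictly monotone on vertical lines.
Consider the equation of Levinson type
\[
 Z_{il}(\zeta)=\delta_{il}+\int_{\zeta\pm\sqrt{-1}\infty}^{\zeta}
 e^{(S_{il}(\zeta)-S_{il})/\lambda}\,(WZ)_{il}\,\dd x ,
\]
where the path is vertical and the sign makes the exponential at most one in modulus.
With $\beta=1/(d(\sigma+1))$, the integral of $|W\dd x|$ along a vertical line is
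$O(\varepsilon(\re\zeta)^{-\beta})$.
So the equation is a contraction on bounded holomorphic matrices on $\Pi_j$,
and its solution is $Z_j=I+O(\varepsilon(\re\zeta_j)^{-\beta})$.
The matrix $F_j=TZ_j$ satisfies $F_j\cdot\eta=A$.
Define $\tilde\eta$ and $\tilde F_j$ in the same way from $\tilde A$.

\medskip\noindent
\emph{Step 2: the transition matrices are almost diagonal.}
Put
\[
 \Omega_0=\{w<6\},\qquad \Omega_j=\{w>4,\ |\arg\zeta_j|<\pi/4\}\quad(j\geq1).
\]
These sets cover $\C$, and they still do so if $\pi/4$ is replaced by $\pi/6$.
For $\zeta\in\Omega_j$, the disc of radius $|\zeta|/4$ around $\zeta$ lies in $\Pi_j$.
Suppose that $\lambda g'=(\eta_i-\eta_l)g$ or $\lambda g'=(\tilde\eta_i-\eta_l)g$ on this disc,
with $i\neq l$.
Along a suitable radius, $\log|g|$ increases at a rate at least $c/|\lambda|$, unless $g=0$. Hence
\begin{equation}\label{eq:decay}
 |g(\zeta)|\leq e^{-c|\zeta|/|\lambda|}\sup|g|,
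\end{equation}
where the supremum is over the disc.

Apply this to the bounded matrix $F_j^{-1}F_k=Z_j^{-1}Z_k$, which transforms $\eta$ to itself.
Its diagonal entries are constant and tend to $1$ at infinity.
So $F_j^{-1}F_k-I$ is negligible on $\Omega_j\cap\Omega_k$, and so is $\tilde F_j^{-1}\tilde F_k-I$.

Next apply \eqref{eq:decay} to $g_j=\tilde F_j^{-1}GF_j$ and to its inverse,
which are $O(e^{\varepsilon/|\lambda|})$ for $w\leq8$.
Their off-diagonal entries are negligible on $\Omega_0\cap\Omega_j$.
Let $\gamma_j$ be the diagonal part of $g_j$.
On $\Omega_0\cap\Omega_j$ it follows that $|\gamma_j^{\pm1}|\leq Ce^{\varepsilon/|\lambda|}$
and that $g_j\gamma_j^{-1}-I$ is negligible.

\medskip\noindent
\emph{Step 3: gluing the diagonal parts.}
Each $\gamma_j$ solves $\lambda\gamma_j'=(\tilde\eta-\eta)\gamma_j$,
so it extends to the part of $\Sigma$ over $\Omega_j$.
The ratios $\gamma_k/\gamma_j$ are locally constant.
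They equal $1+O(e^{-c/|\lambda|})$, because
$g_k=(\tilde F_k^{-1}\tilde F_j)g_j(F_j^{-1}F_k)$.
Their principal logarithms form a \v{C}ech cocycle with values in $\C$
for a fixed finite cover of the part of $\Sigma$ over $w>4$.
The first cohomology of each component is spanned by $\dd x/x$.
So there are locally constant functions $\kappa$ and $\kappa_j$, of size $O(e^{-c/|\lambda|})$,
such that the functions $\gamma_j\exp(\kappa_j+\kappa\log x)$ glue to one function $\gamma$. It satisfies
\begin{equation}\label{eq:gamma}
 \gamma\cdot\eta=\tilde\eta+\lambda\kappa/x,\qquad
 \big|\log|\gamma|\big|\leq C\varepsilon w^{1-\beta}/|\lambda| .
\end{equation}

\medskip\noindent
\emph{Step 4: removing the jumps.}
Set $G_0=G$ on $\Omega_0$ and $G_j=\tilde F_j\gamma F_j^{-1}$ on $\Omega_j$.
By Steps 2 and 3, $G_jG_k^{-1}-I$ is negligible on $\Omega_j\cap\Omega_k$ for all $j,k\geq0$.
Take a subordinate partition of unity $\chi_j$ with bounded gradients,
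and put $\check G=\sum\chi_jG_j$.
Then $\check GG_j^{-1}-I$ is negligible on $\Omega_j$,
and $E=(\bar\partial\check G)\check G^{-1}$ is negligible on $\C$.

Let $\mathcal C$ be the Cauchy transform, so that $\bar\partial\mathcal C$ is the identity.
The equation $R=I-\mathcal C(RE)$ is a contraction on bounded continuous matrices.
Its solution satisfies $\bar\partial(R\check G)=0$.
Thus $G^\sharp=R\check G$ is entire, and the holomorphic matrices $R_j=G^\sharp G_j^{-1}$ satisfy
\begin{equation}\label{eq:R}
 R_j=I+O\big(e^{-c/|\lambda|}/(1+|x|)\big)\qquad\text{on }\Omega_j .
\end{equation}
In particular $G^\sharp$ is invertible.
By \eqref{eq:gamma}, we have $\log^+|(G^\sharp)^{\pm1}|=o(w)$.

\medskip\noindent
\emph{Step 5: the corrected system.}
The matrix $A^\sharp=G^\sharp\cdot A$ is entire. On $\Omega_j$ with $j\geq1$,
\[
 A^\sharp=R_j\cdot\big(\tilde A+\lambda x^{-1}\tilde F_j\kappa\tilde F_j^{-1}\big).
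\]
On the narrower sectors $R_j'=O(|x|^{-2})$, by Cauchy's estimate.
Since $|\theta_i-\theta_l|<1$, we get $x^\Theta R_jx^{-\Theta}\to I$ and $x^\Theta R_j'x^{-\Theta}\to0$ there.
Hence $x^{-\sigma}x^\Theta A^\sharp x^{-\Theta}\to J$ as $x\to\infty$.
By Liouville's theorem, $A^\sharp\in\cN_\Gamma$.
It has the same Stokes data as $A$ by Step 4.
Finally $A^\sharp=R_0\cdot\tilde A$ on $\Omega_0$.
So \eqref{eq:R} shows that $A^\sharp-\tilde A=O(e^{-c/|\lambda|})$ on the unit disc,
and the same bound holds for its coefficients.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\subsection{Reduction to the models}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C_0,\rho_0$ from Proposition~\ref{prop:versal},
and take $\varepsilon$ from Proposition~\ref{prop:rigid} for the radius $\rho_0$.
These constants depend only on $\Gamma$.
Choose $\varepsilon_1$ with $4C_0\varepsilon_1\leq\varepsilon$,
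smaller than the radius of the ball in Proposition~\ref{prop:versal}.
Let $(U_a,A_a)$ be the atlas of Proposition~\ref{prop:close},
and for the moment let $\lambda$ denote the dilated parameter. Define
\[
 \Psi_a(m):=\Phi_{\lambda}(A_a(m)).
\]
This map is regular, and its values lie within $\varepsilon$ of $A_\Gamma$.

Statement (2) holds for small $\delta$ by Proposition~\ref{prop:global}.
Take $\delta$ so small that Definition~\ref{def:atlas}~(ii) holds with $\varepsilon/4$.
For a $\delta$-pair $(m,\tilde m)$, compose the three gauge transformations
\[
 \Psi_a(m)\longrightarrow A_a(m)\longrightarrow A_b(\tilde m)\longrightarrow\Psi_b(\tilde m).
\]
On $|x|<\rho_0$, the composite and its inverse are bounded by
$4e^{3\varepsilon/(4|\lambda|)}\leq e^{\varepsilon/|\lambda|}$ if $\delta$ is small.
Proposition~\ref{prop:rigid} gives (3).

Now apply the inverse of the dilation \eqref{eq:dilation} to the $\Psi_a$.
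This restores the original $\lambda$ and changes only the constants.
Statement (1) follows from Proposition~\ref{prop:versal}~(3),
because the atlas of Proposition~\ref{prop:position} is centered
and the two dilations multiply $\dd x\wedge\dd y$ by inverse factors.
\end{proof}

\begin{Rem}
The proof uses the moduli space only through Lemma~\ref{lem:lax} and the compactness of $K$.
So it applies to other formal types whenever these two facts are available.
It also allows discrete steps.
Let $\mathfrak s$ be a biholomorphism between neighborhoods of $K$
which preserves $\lambda$, the Hitchin fibers,
and, locally in families, the isomorphism class of the connection over $\Delta$.
Then $\mathfrak s$ changes $h$ by $O(\lambda)$ and $A_a$ by a bounded gauge transformation.
So the proof of Proposition~\ref{prop:global}, and hence Theorem~\ref{thm:main},
remains valid for paths containing steps $m\mapsto\mathfrak s(m)$,
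each counted with length $|\lambda|$.
\end{Rem}

\subsection{The first Painlev\'e equation}

\begin{proof}[Proof of Corollary~\ref{cor:PI}]
Here $\sigma=3/2$ and $\Theta=\diag(0,1/2)$.
The elements of $\cN_{A_2}$ are the matrices
\[
 \begin{pmatrix}a_1x+a_0&x^2+b_1x+b_0\\ x+c_0&d_1x+d_0\end{pmatrix}.
\]
Subtract half the trace,
conjugate by a constant upper unipotent matrix to make the diagonal constant,
and translate $x$ so that $b_1+c_0=0$.
This gives a polynomial map onto the family
\[
 L(q,p,t)=\begin{pmatrix}-p&x^2+qx+q^2+t\\ x-q&p\end{pmatrix},
\]
whose spectral curves are $y^2=x^3+tx+p^2-q^3-tq$.
Each of the three operations is an entire gauge transformation with
$\log^+|G^{\pm1}|=O(|x|^2)$, so it preserves the Stokes data.
Each moves the spectral sheaf by a map preserving $\dd x\wedge\dd y$.
Let $(q_a,p_a,t_a)$ be the composite of $\Psi_a$ with this polynomial map.

(1) With $B=\left(\begin{smallmatrix}0&x+2q\\1&0\end{smallmatrix}\right)$,
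the equation $\lambda\partial_tL=\lambda B'+[B,L]$ is
\[
 \lambda\dot q=2p,\qquad \lambda\dot p=3q^2+t,
\]
which is \eqref{eq:PI}.
We use three classical facts \cite{JMU,FIKN}:
the solutions are meromorphic on $\C$,
the Stokes data of $L$ are constant along them,
and for fixed $t$ the Stokes data determine $(q,p)$.
Hence two matrices $L$ with the same Stokes data lie on the same solution.
By Theorem~\ref{thm:main}~(3), the solution $q(t)$ passes through a point
exponentially close to $(q_b,p_b,t_b)(\tilde m)$.
Near this point $\dot q$ and $\dot p$ are $O(1/|\lambda|)$.
Moving $t$ to $t_b(\tilde m)$ gives the estimate, after decreasing $c$ and $\delta$.

(2) By Theorem~\ref{thm:main}~(1), the curve of $L$ at $m_0$ has a cusp.
So $t=0$, and the cusp is the origin.
The sheaf is not invertible there, so $L$ vanishes at $x=0$.
Thus $(q,p,t)=0$ and $L=A_\Gamma$.
Put $P=y-A_\Gamma$ and $\cS=\cS(A_\Gamma)$.
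The first order deformations of the germ of $\cS$, modulo changes of coordinates, form the quotient
\[
 \operatorname{Mat}_2(\C\{x,y\})\big/\{\alpha P+P\beta+v(P)\}
\]
of $\Ext^1(\cS,\cS)_0$, where $\alpha,\beta$ are matrices and $v$ is a vector field.
By Theorem~\ref{thm:main}~(1), the map from $T_{m_0}\cM_0$ to this quotient is, up to sign,
\[
 \dd q_a\begin{pmatrix}0&x\\-1&0\end{pmatrix}
 +\dd p_a\begin{pmatrix}-1&0\\0&1\end{pmatrix}
 +\dd t_a\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
These three matrices have weights $1/2$, $0$ and $-1/2$.
The relations of weight at most $1/2$ are spanned by $I$ and
$A_\Gamma'=\left(\begin{smallmatrix}0&2x\\1&0\end{smallmatrix}\right)$.
So the three classes are linearly independent.

The first two fix $\det P$ to first order.
They are therefore deformations of a sheaf on the fixed curve,
and they are trivial on a punctured neighborhood of the cusp.
Gluing them to the trivial deformation elsewhere gives tangent vectors to $\cM_0$ at $m_0$.
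So the image of $(\dd q_a,\dd p_a,\dd t_a)$ contains $(1,0,0)$ and $(0,1,0)$.
Finally, the first order deformation of the curve is $x\,\dd t_a$.
Thus $\dd t_a$ is nonzero on a tangent vector which deforms the cusp nontrivially,
and the image is $\C^3$.
\end{proof}

\end{document}
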